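\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\newcommand{\eps}{\varepsilon}
\newcommand{\out}{\mathcal O}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title{A Damanik--Killip theorem for regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an infinite $(q+1)$-regular graph with finite-dimensional
spectral subspace above $2\sqrt q$ has no singular continuous spectrum,
and that its absolutely continuous part is unitarily equivalent to the
adjacency operator of the tree. Nothing is assumed about the cycles of
the graph. We also determine the adjacency operator of every infinite
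Ramanujan graph up to unitary equivalence: it is that of the tree, except
for an explicit family having in addition a simple eigenvalue at zero.
\end{abstract}

\maketitle

\section{Introduction}

We first fix notation. Throughout, $G$ is an infinite connected graph with
vertex set $V$, all of whose vertices have degree $q+1\geq3$. Loops and
multiple edges are allowed. Edges are oriented: $e$ runs from $e^-$ to
$e^+$, and $\bar e\neq e$ is its reversal. The adjacency operator on
$l^2(V)$ is
$$(Au)(x)=\sum_{e^-=x}u(e^+).$$
For the $(q+1)$-regular tree we denote this operator by $A_T$. Its spectrum
is
$$I=[-2\sqrt q,2\sqrt q],$$
and $G$ is called \emph{Ramanujan} if $\sigma(A)\subseteq I$.

A \emph{walk} is a sequence of consecutive edges, possibly of length zero.
A \emph{path} is a walk in which no edge is immediately followed by its
reversal; vertices may repeat. For $K\subseteq V$ and $x,y\notin K$, set
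\begin{equation}\label{poincare}
P_K(x,y)=\sum_\omega q^{-|\omega|/2},
\end{equation}
where $\omega$ runs over the paths from $x$ to $y$ that avoid $K$, and
$|\omega|$ is the length. We call a finite nonempty set $K$
\emph{admissible} if all the series \eqref{poincare} converge. A finite set
containing an admissible set is again admissible.

We prove the following.

\begin{theorem}\label{main}
These three conditions on $G$ are equivalent:
\begin{enumerate}
\item The spectral subspace of $A$ for $(2\sqrt q,\infty)$ is finite
dimensional.
\item $G$ has an admissible set.
\item $A$ is unitarily equivalent to $A_T\oplus\Lambda$, where $\Lambda$
(which may be absent) is pure point and has finitely many eigenvalues
outside $I$, counted with multiplicity.
\end{enumerate}
When they hold, the eigenvalues of $A$ have bounded multiplicity, and those
in $I$, repeated according to multiplicity, obey
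\begin{equation}\label{evsum}
\sum_j\lambda_j^2(4q-\lambda_j^2)<\infty.
\end{equation}
Moreover, each matrix element of $(z-A)^{-1}$ extends continuously from the
upper half-plane to every point of $I\setminus\{0,\pm2\sqrt q\}$ that is
not an eigenvalue.
\end{theorem}

For Ramanujan graphs we can identify $\Lambda$. Let $Y$ be a finite
connected bipartite $(q+1)$-regular graph. Form $G_Y$ by placing a new
vertex at the midpoint of each edge of $Y$, and joining each new vertex to
the roots of $q-1$ new rooted trees in which every vertex has $q$
children.\footnote{Such subdivided subgraphs are familiar as obstructions
to vertex expansion in finite graphs \cite{Kahale,KK}. In \cite{KK} they
are also shown to carry null vectors.}

\begin{theorem}\label{ram}
Each $G_Y$ is Ramanujan, and its adjacency operator is unitarily equivalent
to $A_T\oplus0$, with a one-dimensional second summand. For every other
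infinite connected $(q+1)$-regular Ramanujan graph, $A$ is unitarily
equivalent to $A_T$, and so has purely absolutely continuous spectrum.
\end{theorem}

Damanik and Killip \cite{DK} proved that a discrete half-line Schr\"odinger
operator with finitely many bound states has no embedded singular spectrum,
and \cite{DKS} extends this to the whole line. Those proofs use Pr\"ufer
variables and subordinacy theory, which are one-dimensional tools. In
Euclidean space, Safronov \cite{Safronov} deduced from the absence of bound
states that absolutely continuous spectrum is present, but not that it is
pure. Theorems \ref{main} and \ref{ram} settle the corresponding problem
for regular graphs, where the tree is the free system and the cycles are
the perturbation.

To our knowledge, the spectral type was previously understood in two cases.
The first is that of graphs with finitely many independent cycles, treated
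by Colin de Verdi\`ere and Truc \cite{CT}; see \cite{APW} for the theory of
resonances with finitely many funnels and cusps. The second is that in
which \eqref{poincare} converges with $K=\emptyset$. Absolute continuity is
then immediate from the classical formula \eqref{green} below. Neither case
covers all Ramanujan graphs. These are abundant, since every infinite
connected regular graph is a subgraph of one \cite{AGV}, and the Ramanujan
property only places $q^{-1/2}$ in the closed disk of convergence of the
series counting paths.\footnote{This is the cogrowth formula
\cite{Grigorchuk,Northshield}; the equivalence of (1) and (2) is a version
of it at infinity. The distinction between the convergent and divergent
cases is discussed in \cite{Nagnibeda}. A relative of Theorem \ref{ram} is
Kendall's theorem \cite{Kendall} that the transition probabilities of an
irreducible Markov chain are Fourier coefficients of measures that are
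absolutely continuous apart from atoms at roots of unity.}

Some hypothesis is needed in Theorem \ref{main}, as even Cayley graphs can
have singular continuous spectrum (see the discussion in \cite{Bordenave}).
Nonzero embedded eigenvalues do occur under (1): two adjacent vertices with
the same remaining neighbors produce the eigenvalue $-1$. We do not know
whether $\Lambda$ can be infinite dimensional.

The proof is organized as follows. Section 2 collects facts about sums over
paths. In Section 3 we construct an admissible set from the ratios of
neighboring values of a minimal positive solution at
$2\sqrt q$.\footnote{For Jacobi matrices, ratios of solutions at the edges
of the spectrum give the Verblunsky coefficients. See \cite{DK}, and
\cite{Ryckman} for the version with minimal solutions.} In Section 4 we use
an admissible set to define \emph{outgoing} solutions of $Au=\lambda u$, and
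show that the resolvent can be singular only where such a solution exists.

At that stage the exceptional energies are the zeros of a function known
only to be continuous up to $I$, so they might form a Cantor set. The
central step, carried out in Section 5, rules this out. Write $K'$ for the
set of vertices at distance at most one from $K$.

\begin{proposition}\label{key}
Let $K$ be admissible. There is a constant $C$ such that every real
outgoing solution $u$, at any $\lambda\in I\setminus\{0,\pm2\sqrt q\}$,
satisfies
$$\lambda^2(4q-\lambda^2)\sum_{x\in V}u(x)^2\leq C\sum_{x\in K'}u(x)^2.$$
\end{proposition}

This takes the place of Agmon's bootstrap \cite{Agmon}. No rate of
convergence in \eqref{poincare} is available, and we use convexity instead.
In Section 6 we find the multiplicity of the continuous spectrum:

\begin{proposition}\label{ac}
If $G$ has an admissible set, then the absolutely continuous part of $A$ is
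unitarily equivalent to multiplication by $\lambda$ on
$L^2(I,d\lambda;l^2(\mathbb N))$.
\end{proposition}

Sections 7 and 8 complete the proofs of the two theorems.

\section{Sums over paths}

Write $e\to f$ if $f^-=e^+$ and $f\neq\bar e$, and call $f$ a
\emph{successor} of $e$. Each edge has $q$ successors, and $e\to f$ if and
only if $\bar f\to\bar e$. Fix a finite nonempty set $K$. For a function
$g$ on edges, define
$$(Bg)(e)=\begin{cases}q^{-1/2}\sum_{e\to f}g(f),&e^+\notin K,\\
0,&e^+\in K,\end{cases}$$
and consider the matrices
$$N_\zeta=\sum_{n\geq0}(\sqrt q\,\zeta B)^n,\qquad N=\sum_{n\geq0}B^n.$$
Thus $N_\zeta(e,f)$ is the sum of $\zeta^n$ over the paths
$(e_0,\dots,e_n)$ with $e_0=e$ and $e_n=f$ whose interior vertices
$e_0^+,\dots,e_{n-1}^+$ lie outside $K$. Reversing paths gives
\begin{equation}\label{reverse}
N(e,f)=N(\bar f,\bar e),
\end{equation}
and iteration gives
\begin{equation}\label{minimal}
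g,r\geq0,\quad g\geq r+Bg\qquad\Longrightarrow\qquad g\geq Nr.
\end{equation}
Let $\chi$ be the indicator function of $\{e:e^+\in K\}$, and put
$$\eta=\eta_K=N\chi,\qquad\text{so that}\qquad\eta=\chi+B\eta.$$

\begin{lemma}\label{finite}
If $K$ is admissible, then $N$ and $\eta$ have finite entries. Conversely,
if $\eta(e)<\infty$ whenever $e^-\notin K$, then $K$ is admissible.
\end{lemma}

\begin{proof}
We have $N(e,f)\leq1+P_K(e^+,f^-)$, with the last term omitted if either
vertex is in $K$. As $\chi$ has finite support, the first claim follows.

For the converse, let $x,y\notin K$ and fix a shortest path $\sigma$ from
$y$ to $K$. Given a path $\omega$ from $x$ to $y$ avoiding $K$, append
$\sigma$ and cancel backtracking. The result is a path from $x$, of length
at most $|\omega|+|\sigma|$, that meets $K$ only at its last vertex. We
recover $\omega$ from it by appending the reversal of $\sigma$ and
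cancelling again. Hence
$P_K(x,y)\leq q^{|\sigma|/2}\sum_{e^-=x}\eta(e)$.
\end{proof}

Now let $K$ be admissible. For $x\notin K$ put $s(x)=\sum_{e^-=x}\eta(e)$,
which is positive because $G$ is connected. The equation
$\eta(\bar e)=(B\eta)(\bar e)$ reads
\begin{equation}\label{s}
s(e^-)=\eta(e)+\sqrt q\,\eta(\bar e)\qquad(e^-\notin K).
\end{equation}
Let $A_K$ denote the compression of $A$ to $l^2(V\setminus K)$.

\begin{lemma}\label{schur}
If $K$ is admissible, then $\|A_K\|\leq2\sqrt q$. Consequently the spectral
subspace of $A$ for $\mathbb R\setminus I$ has dimension at most $2|K|$.
\end{lemma}

\begin{proof}
For $x\notin K$, two applications of \eqref{s} give
$$(A_Ks)(x)\leq\sum_{e^-=x}\bigl(\sqrt q\,\eta(e)+\eta(\bar e)\bigr)
=\sqrt q\,s(x)+\frac{(q+1)s(x)-s(x)}{\sqrt q}=2\sqrt q\,s(x).$$
Apply Schur's test, and then the min-max principle.
\end{proof}

\section{Proof of Theorem \ref{main} ($(1)\Rightarrow(2)$)}

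Let $L=2\sqrt q-A$. To a positive function $h$ on $V$ we associate
\begin{equation}\label{xi}
\xi(e)=\sqrt q\,h(e^+)-h(e^-).
\end{equation}
A direct computation shows that
\begin{equation}\label{xi rec}
\xi(e)-q^{-1/2}\sum_{e\to f}\xi(f)=(Lh)(e^+).
\end{equation}
We will use $\xi$ to dominate $\eta$, so we need to control its sign.

\begin{lemma}\label{harnack}
Let $K\subseteq V$, possibly empty. Suppose that $h>0$, that $Lh\geq0$ off
$K$, and that $\xi(e)\geq0$ whenever $e^-\notin K$ and $e^+\in K$. Then
$\xi(e)\geq0$ whenever $e^-\notin K$.
\end{lemma}

\begin{proof}
Suppose $e_0^-\notin K$ and $\xi(e_0)<0$. Then $e_0^+\notin K$, so by
\eqref{xi rec} some successor $e_1$ has $\xi(e_1)\leq q^{-1/2}\xi(e_0)<0$.
Continuing, we obtain an infinite path whose vertices $x_j=e_j^-$ obey
$$q^{(j+1)/2}h(x_{j+1})-q^{j/2}h(x_j)=q^{j/2}\xi(e_j)\leq\xi(e_0)<0.$$
Summing over $j$ contradicts $h>0$.
\end{proof}

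Call a walk \emph{steep} if $h(e^+)\geq\sqrt q\,h(e^-)$ for each of its
edges.

\begin{lemma}\label{solution}
Assume (1). There are a finite nonempty set $F$ and a function $h>0$ such
that $Lh=0$ off $F$ and no infinite steep walk starts in $F$.
\end{lemma}

\begin{proof}
There is a finite nonempty $F_0$ with $A_{F_0}\leq2\sqrt q$. Otherwise we
could find infinitely many finitely supported $\varphi$ with
$\langle\varphi,L\varphi\rangle<0$ and with supports at mutual distance at
least two, contrary to (1). Since $A_{F_0}$ has nonnegative entries,
$\|A_{F_0}\|\leq2\sqrt q$.

For $t>2\sqrt q$ let $R_t=(t-A_{F_0})^{-1}$. The quotient
\begin{equation}\label{passage}
R_t(x,v)/R_t(v,v)
\end{equation}
is the sum of $t^{-|\omega|}$ over the walks from $x$ that avoid $F_0$ and
end on their first visit to $v$. If there is such a walk of length $k$,
then \eqref{passage} is at most $t^k$, because
$A_{F_0}R_t\delta_v\leq tR_t\delta_v$. So this sum remains finite at
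$t=2\sqrt q$.

Let $F=F_0'$, and let $h_n(x)$ be the sum of $(2\sqrt q)^{-|\omega|}$ over
the walks from $x$, of length at most $n$, that end on their first visit to
$F$. For $x\notin F$ these walks avoid $F_0$, so $h_n$ increases to a
finite positive limit $h$. Each $h_n$ has finite support, and $h_n=h=1$ on
$F$. Off $F$ we have $Lh_n=2\sqrt q\,(h_n-h_{n+1})\leq0$ and $Lh=0$. With
$\varphi_n=h_n/h$, the ground state representation gives
\begin{align*}
E_n&:=\frac12\sum_eh(e^-)h(e^+)\bigl(\varphi_n(e^+)-\varphi_n(e^-)\bigr)^2\\
&\phantom{:}=\langle h_n,Lh_n\rangle-\sum_{x\in V}\varphi_n(x)^2h(x)(Lh)(x)
\leq\sum_{x\in F}(Lh_n-Lh)(x)\longrightarrow0.
\end{align*}

Suppose $x_0\in F,x_1,x_2,\dots$ are the vertices of an infinite steep walk.
They are distinct, and $h(x_j)\geq q^{j/2}$. As $\varphi_n(x_0)=1$ and
$\varphi_n(x_j)=0$ for large $j$, Cauchy--Schwarz yields
$1\leq E_n\sum_jq^{-j}$ for every $n$, a contradiction.
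\end{proof}

To prove (2), take $F$ and $h$ from Lemma \ref{solution}, and let
$K\supseteq F$ be the set of vertices reached by steep walks from $F$. By
K\"onig's lemma, $K$ is finite. If $e^-\notin K$ and $e^+\in K$, then
$\bar e$ is not steep, which means $\xi(e)>0$. Let $c>0$ be the minimum of
$\xi$ over these finitely many edges.

By Lemma \ref{harnack} and \eqref{xi rec}, we have $\xi\geq0$ and
$\xi\geq c\chi+B\xi$ on $\{e:e^-\notin K\}$. Only values on this set enter
$B\xi$, so iteration gives $c\eta\leq\xi$ there. By Lemma \ref{finite}, $K$
is admissible.

\section{Outgoing solutions}

In this section and the next, $K$ is a fixed admissible set. For $\im z>0$
define $\zeta=\zeta(z)$ by
$$z=q\zeta+\zeta^{-1},\qquad|\zeta|<q^{-1/2}.$$
Then $\im\zeta<0$, and $\zeta$ extends continuously to the real axis, with
$$\zeta(\lambda)=q^{-1/2}e^{-i\theta}\qquad\text{for}\quad
\lambda=2\sqrt q\cos\theta,\quad0\leq\theta\leq\pi.$$

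For $x\notin K$ let $d(x)$ be the number of edges from $x$ to $K$. With
inner products linear in the second argument, $w\in l^2(V\setminus K)$ obeys
\begin{equation}\label{dissip}
\im\langle w,(z-A_K-\zeta d)w\rangle
=\im z\,\|w\|^2+|\im\zeta|\,\langle w,dw\rangle.
\end{equation}
Hence $\Gamma(z)=(z-A_K-\zeta d)^{-1}$ exists and is analytic for
$\im z>0$. Its matrix elements are
\begin{equation}\label{green}
\Gamma(x,y;z)=\frac{\zeta}{1-\zeta^2}\sum_\omega\zeta^{|\omega|},
\end{equation}
with $\omega$ as in \eqref{poincare}.\footnote{This is the classical
generating function for paths; see \cite{Bartholdi}. The passage from $u$
to the edge function \eqref{a} is also standard; see \cite{Anantharaman}.}
Indeed, the matrices $W_n$ counting paths of length $n$ that avoid $K$
satisfy $W_0=1$, $W_1=A_K$, $W_2=A_K^2-(q+1-d)$, and
$W_{n+1}=A_KW_n-(q-d)W_{n-1}$ for $n\geq2$. This gives \eqref{green} for
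large $|z|$, and analytic continuation does the rest. By admissibility,
\eqref{green} extends continuously to $\im z\geq0$.

Taking $w=\Gamma(z)\delta_x$ in \eqref{dissip} gives
$\im z\,\|\Gamma(z)\delta_x\|^2\leq|\Gamma(x,x;z)|$. Since the matrix
$\Gamma$ is symmetric, it follows that
\begin{equation}\label{half}
\bigl|(\Gamma(\lambda+i\eps)v)(x)\bigr|\leq C_x\,\eps^{-1/2}\|v\|
\qquad(\lambda\in I,\ \eps>0).
\end{equation}
Here and below, a function on $V$ is restricted to $V\setminus K$ before
$\Gamma$ is applied.

For a function $u$ on $V$, and $x\notin K$, set
$$(b_zu)(x)=\sum_{e^-=x,\ e^+\in K}\bigl(u(e^+)-\zeta(z)u(x)\bigr).$$
This is supported in $K'\setminus K$ and depends only on $u|_{K'}$. Off $K$
we have
\begin{equation}\label{split}
(z-A_K-\zeta d)u=b_zu+(z-A)u.
\end{equation}
So for $u\in l^2(V)$ and $\im z>0$,
\begin{equation}\label{rep}
u=\Gamma(z)\bigl[b_zu+(z-A)u\bigr]\quad\text{off }K.
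\end{equation}
We say that $u:V\to\mathbb C$ is an \emph{outgoing solution} at
$\lambda\in I$ if
$$Au=\lambda u\quad\text{on }V,\qquad
u=\Gamma(\lambda)b_\lambda u\quad\text{off }K.$$
Let $\out(\lambda)$ be the space of these. An outgoing solution is
determined by its values on $K'$, so $\dim\out(\lambda)\leq|K'|$.

\begin{proposition}\label{outgoing}
Let $\lambda\in I$.
\begin{enumerate}
\item Every $l^2$ solution of $Au=\lambda u$ lies in $\out(\lambda)$.
\item $\out(\lambda)$ is closed under complex conjugation.
\item If $\out(\lambda)=\{0\}$, then the matrix elements of $(z-A)^{-1}$
extend continuously to a neighborhood of $\lambda$ in $\{\im z\geq0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), take $z=\lambda+i\eps$ in \eqref{rep}, and let $\eps\downarrow0$
using \eqref{half}.

For (2), let $u\in\out(\lambda)$ and $z=\lambda+i\eps$. Define
$u_\eps\in l^2(V)$ to be $u$ on $K$ and $\Gamma(z)b_\lambda u$ off $K$.
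Then $u_\eps\to u$ pointwise. By \eqref{split}, $r_\eps=(z-A)u_\eps$ is
supported in $K'$, and it tends to $(\lambda-A)u=0$. Therefore
$$\eps\|u_\eps\|^2=\im\langle u_\eps,r_\eps\rangle\longrightarrow0.$$
Applying \eqref{rep} to the conjugate gives
$$\overline{u_\eps}=\Gamma(z)\bigl[b_z\overline{u_\eps}+\overline{r_\eps}
+2i\eps\,\overline{u_\eps}\bigr]\quad\text{off }K.$$
By \eqref{half}, the last term contributes at most
$2C_x\eps^{1/2}\|u_\eps\|\to0$ at $x$. Hence
$\bar u=\Gamma(\lambda)b_\lambda\bar u$ off $K$.

For (3), define a matrix $S(z)$ on $\mathbb C^{K'}$ by
$$S(z)v=\begin{cases}(z-A)v&\text{on }K,\\
v-\Gamma(z)b_zv&\text{on }K'\setminus K.\end{cases}$$
It is continuous on $\im z\geq0$. If $S(\lambda)v=0$, extend $v$ to $V$ by
$\Gamma(\lambda)b_\lambda v$. By \eqref{split} the extension lies in
$\out(\lambda)$, so $v=0$. Thus $S(z)$ is invertible near $\lambda$. For
$u=(z-A)^{-1}\delta_y$, equation \eqref{rep} shows that $S(z)(u|_{K'})$
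equals $\delta_y$ on $K$ and $\Gamma(z)\delta_y$ on $K'\setminus K$. So
$u|_{K'}$ extends continuously, and by \eqref{rep} so does every value of
$u$.
\end{proof}

We will need the outgoing condition in terms of edges. Given a solution of
$Au=\lambda u$, and $\zeta=\zeta(\lambda)$, define
\begin{equation}\label{a}
a(e)=u(e^+)-\zeta u(e^-).
\end{equation}
Since $\lambda=q\zeta+\zeta^{-1}$, every edge satisfies
\begin{equation}\label{a rec}
a(e)=\zeta\sum_{e\to f}a(f).
\end{equation}

\begin{lemma}\label{edge form}
If $u\in\out(\lambda)$, then $a=N_\zeta(\chi a)$. In particular
$|a|\leq N(\chi|a|)$.
\end{lemma}

\begin{proof}
Let $\tilde a=N_\zeta(\chi a)$. For $x\notin K$, separating the last edge
of each path and using \eqref{green} gives
$$\sum_{f^-=x}\tilde a(f)=(\zeta^{-1}-\zeta)
\bigl(\Gamma(\lambda)b_\lambda u\bigr)(x)=(\zeta^{-1}-\zeta)u(x).$$
If $e^+\notin K$, then $\tilde a$ obeys \eqref{a rec} at $e$, and so
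$$\tilde a(e)+\zeta\tilde a(\bar e)=(1-\zeta^2)u(e^+)=a(e)+\zeta a(\bar e).$$
If $e^+\in K$, then $\tilde a(e)=a(e)$. Thus $c=\tilde a-a$ satisfies
$|c(e)|\leq|\zeta|\,|c(\bar e)|$ for all $e$, which forces $c=0$.
\end{proof}

\section{The square-summability result}

Here we prove Proposition \ref{key}. Let $u\in\out(\lambda)$ be real, with
$0<\theta<\pi$. We use the reality of $u$ through the identity
\begin{equation}\label{imag}
\im a(e)=q^{-1/2}\sin\theta\;u(e^-),
\end{equation}
whose right side is the same for all edges leaving a given vertex.

Let $M=\max\{|a(e)|:e^+\in K\}$, so that $M^2\leq4\sum_{K'}u^2$. By Lemma
\ref{edge form}, $|a|\leq M\eta$. Put $Q=|a|^2/\eta$, with $Q=0$ where
$\eta=0$, and
$$D=(1-\chi)(BQ-Q).$$

\begin{lemma}\label{global}
We have $D\geq0$ and
$$\sum_f\eta(\bar f)D(f)\leq M^2\sum_{e^-\in K}\eta(e).$$
\end{lemma}

\begin{proof}
If $e^+\notin K$, then \eqref{a rec} and Cauchy--Schwarz give
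$$|a(e)|^2\leq(BQ)(e)\,(B\eta)(e)=(BQ)(e)\,\eta(e).$$
So $D\geq0$. The function $g=M^2\eta-Q$ is nonnegative, and $g=D+Bg$ at
edges with $e^+\notin K$. At the other edges $D+Bg=0$. By \eqref{minimal},
$ND\leq g\leq M^2\eta$. Now sum over the edges with $e^-\in K$, noting that
$\sum_{e^-\in K}N(e,f)=\eta(\bar f)$ by \eqref{reverse}.
\end{proof}

For $x\notin K$, the numbers $p(e)=\eta(e)/s(x)$, with $e^-=x$, sum to one.
Let $\osc(x)$ be the difference between the largest and the smallest of
them.

\begin{lemma}\label{local}
For $x\notin K$,
$$\sum_{f^+=x}\eta(\bar f)D(f)\geq q^{-3/2}\sin^2\theta\;\osc(x)^2u(x)^2.$$
\end{lemma}

\begin{proof}
We may assume $u(x)\neq0$. List the edges leaving $x$ as $e_0,\dots,e_q$,
write $a_j=a(e_j)$ and $p_j=p(e_j)$, and arrange that
$p_0\geq\dots\geq p_q$. By \eqref{imag} no $a_j$ vanishes, so every $p_j$
is positive. Computing $Q(\bar e_i)$ from \eqref{a rec} and \eqref{s}, we
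find that the left side of the claim equals
$$q^{-1/2}\sum_ip_i\Biggl(\sum_{j\neq i}\frac{|a_j|^2}{p_j}
-\frac{\bigl|\sum_{j\neq i}a_j\bigr|^2}{1-p_i}\Biggr).$$
Each bracket is the sum of the same expressions formed from the real and
from the imaginary parts of the $a_j$, and both are nonnegative. We keep
only the imaginary parts, and only the term $i=1$. By \eqref{imag}, what
remains is $q^{-3/2}\sin^2\theta\,u(x)^2$ times
$$p_1\Biggl(\sum_{j\neq1}\frac1{p_j}-\frac{q^2}{1-p_1}\Biggr)
=\frac{p_1}{1-p_1}\sum_{\substack{j<k\\ j,k\neq1}}
\frac{(p_j-p_k)^2}{p_jp_k}.$$
Since $q\geq2$, the pair $(j,k)=(0,q)$ occurs in this sum. It contributes
at least $(p_0-p_q)^2$, because $p_1\geq p_q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let
$$c=\frac1{1+\sqrt q}-\frac1{1+q}>0,\qquad U=\{x\notin K:\osc(x)<c\}.$$
Lemmas \ref{global} and \ref{local} give
\begin{equation}\label{off U}
\sin^2\theta\sum_{x\notin U}u(x)^2\leq C\sum_{x\in K'}u(x)^2,
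\end{equation}
with $C$ independent of $u$ and $\lambda$.

No edge has both ends in $U$. To see this, take an edge with both ends
outside $K$, oriented so that $\eta(e)\geq\eta(\bar e)$. By \eqref{s},
$p(e)\geq(1+\sqrt q)^{-1}$. The smallest value of $p$ at $e^-$ is at most
$(1+q)^{-1}$, so $e^-\notin U$.

Consequently, the equation $\lambda u=Au$ on $U$ involves only values of
$u$ off $U$ on its right side. As $\|A\|\leq q+1$,
$$\lambda^2\sum_{x\in U}u(x)^2\leq(q+1)^2\sum_{x\notin U}u(x)^2.$$
Combine this with \eqref{off U} and $4q-\lambda^2=4q\sin^2\theta$.
\end{proof}

\section{The absolutely continuous spectrum}

To prove Proposition \ref{ac}, we find many edges beyond which $G$ is
nearly a tree, in the following sense.

\begin{lemma}\label{exits}
Suppose $G$ has an admissible set. For all $m\geq1$ and $\delta>0$ there
are an admissible set $K$ and $m$ distinct edges $e$ with $e^-\in K$ and
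$\eta_K(e)<\delta$.
\end{lemma}

\begin{proof}
Let $K\subseteq K^*$ be admissible, write $\eta=\eta_K$, and let $N^*$ be
the matrix $N$ for $K^*$. Splitting paths at their first arrival in $K^*$
gives
\begin{equation}\label{enlarge}
\eta(e)=\sum_{g^+\in K^*}N^*(e,g)\eta(g),\qquad\text{while}\qquad
\eta_{K^*}(e)=\sum_{g^+\in K^*}N^*(e,g).
\end{equation}
Only edges with $g=e$ or $g^-\notin K^*$ contribute to these sums.

We first treat $m=1$. The quantity $\tau_n=\sum_{e^-\in K}(B^n\eta)(e)$ is
the tail of a convergent series, so $\tau_{2k}<1$ for some $k$. As $G$ is
infinite, there is a path $(e_0,\dots,e_k)$ starting in $K$ with $e_j^+$ at
distance $j+1$ from $K$. Its $q^k$ continuations to $(e_0,\dots,e_{2k})$
do not return to $K$, so the average of $\eta(e_{2k})$ over them is at most
$\tau_{2k}$. Fix one with $\eta(e_{2k})<1$. For $j\geq2k$, let $e_{j+1}$ be
a successor of $e_j$ minimizing $\eta$. Inductively $\eta(e_j)<1$, so
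$e_j^+\notin K$ and $\eta(e_{j+1})\leq q^{-1/2}\eta(e_j)$.

Put $\alpha_j=q^{j/2}\eta(e_j)$ and $\beta_j=q^{j/2}\eta(\bar e_j)$.
Applying \eqref{s} to $\bar e_j$ and to $e_{j+1}$ shows
$$\beta_{j+1}-\beta_j=q^{1/2}\alpha_j-q^{-1/2}\alpha_{j+1},\qquad\beta_0=1.$$
We always have $\alpha_{j+1}\leq q\alpha_j$, so $\beta_j\geq1$. For
$j\geq2k$ the $\alpha_j$ are nonincreasing. Hence $\beta_j$ grows at most
linearly, and
\begin{equation}\label{beta}
\beta_j\geq(q^{1/2}-q^{-1/2})(j-2k)\alpha_t\qquad(2k\leq j\leq t).
\end{equation}
In particular $\eta(\bar e_t)$ is positive and tends to zero, so there are
infinitely many $t$ with $e_t\notin\{e_0,\dots,e_{t-1}\}$.

For such $t$ take $K^*=K\cup\{e_0^+,\dots,e_{t-1}^+\}$ and $e=e_t$ in
\eqref{enlarge}. Every contributing $g$ differs from $e_0,\dots,e_{t-1}$.
So either $g^+\in K$ and $\eta(g)=1=\eta(\bar e_0)$, or $g\to\bar e_j$ for
some $j<t$ and $\eta(g)\geq q^{-1/2}\eta(\bar e_j)$. Therefore
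$$\eta_{K^*}(e_t)\leq\sqrt q\,\max_{j<t}\,q^{-(t-j)/2}\,
\frac{\alpha_t}{\beta_j}.$$
This tends to zero: use $\beta_j\geq1$ for $j\leq t/2$, and \eqref{beta}
for $j>t/2$. The case $m=1$ follows.

Now suppose $K$ and the edges $f_1,\dots,f_m$ are as in the statement, with
$\delta<1$. Let $K^*=K\cup\{f_1^+\}$. If $e\neq f_1$, then every $g$
contributing to \eqref{enlarge} differs from $f_1$, so that $g^+\in K$ or
$g\to\bar f_1$. Thus $\eta_{K^*}(e)\leq\sqrt q\,\eta(e)$. The successors of
$f_1$ have $\eta<\sqrt q\,\delta$. Together with $f_2,\dots,f_m$, they give
at least $m+1$ edges starting in $K^*$ with $\eta_{K^*}<q\delta$. Since
$\delta$ was arbitrary, this completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ac}]
Fix $m\geq1$ and $0<\kappa<1$. Take $K$ and $e_1,\dots,e_m$ from Lemma
\ref{exits} with $\delta=\kappa/\sqrt{qm}$, and put $x_i=e_i^+\notin K$. By
the definition of $\eta$,
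\begin{equation}\label{count}
\sum_{y\notin K}P_K(x_i,y)d(y)=1+\sqrt q\,\eta(e_i)<1+\kappa/\sqrt m.
\end{equation}
In particular $d(x_i)=1$, so the $x_i$ are distinct.

Let $\varphi$ be a unit vector supported in $\{x_1,\dots,x_m\}$. For
$z=\lambda+i\eps$ with $\lambda=2\sqrt q\cos\theta$, let
$w=(\zeta^{-1}-\zeta)\Gamma(z)\varphi$. By \eqref{green} and \eqref{count},
$\sum_yd(y)|w(y)-\varphi(y)|\leq\kappa$. Hence
$|\langle w,\varphi\rangle-1|\leq\kappa$ and
$\langle w,dw\rangle\leq1+3\kappa$. From \eqref{dissip} we get
\begin{align*}
\eps\|w\|^2&=\im\bigl[(\zeta^{-1}-\zeta)\langle w,\varphi\rangle\bigr]
-|\im\zeta|\,\langle w,dw\rangle\\
&\geq\im(\zeta^{-1})-\kappa\bigl(|\zeta|^{-1}+4|\zeta|\bigr).
\end{align*}
As $\eps\downarrow0$, the last expression has a limit that is at least
$\sqrt q\,(\sin\theta-3\kappa)$.

On the other hand, $w=(z-A_K)^{-1}\psi_\eps$ with
$\psi_\eps=(\zeta^{-1}-\zeta)\varphi+\zeta dw$. This vector is supported in
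$K'\setminus K$ and converges to a vector $\psi$ that depends linearly on
$\varphi$. Let $\Sigma$ be the matrix spectral measure of $A_K$ for the
vectors $\delta_x$, $x\in K'\setminus K$, and let $\Sigma'$ be its Lebesgue
density. By Fatou's theorem on Poisson integrals, for almost every
$\lambda\in I$ and all $\varphi$,
$$\pi\langle\psi,\Sigma'(\lambda)\psi\rangle
=\lim_{\eps\downarrow0}\eps\|w\|^2\geq\sqrt q\,(\sin\theta-3\kappa).$$
So $\Sigma'(\lambda)$ has rank at least $m$ almost everywhere on
$\{\sin\theta>3\kappa\}$, and the absolutely continuous spectrum of $A_K$
has multiplicity at least $m$ there.

The same holds for $A$, since finite rank perturbations preserve the
absolutely continuous part up to unitary equivalence
\cite[Chapter X]{Kato}. Letting $\kappa\downarrow0$ and then $m\to\infty$,
we see that the multiplicity is infinite almost everywhere on $I$. By Lemma
\ref{schur} it is zero off $I$.
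\end{proof}

\section{Proof of Theorem \ref{main} ($(2)\Rightarrow(3)$)}

Let $K$ be admissible. Lemma \ref{schur} takes care of the spectrum outside
$I$. Let $\lambda\in I\setminus\{0,\pm2\sqrt q\}$. By Proposition
\ref{outgoing}(2), $\out(\lambda)$ is spanned by real functions, and by
Proposition \ref{key} these lie in $l^2$. So if $\lambda$ is not an
eigenvalue, then $\out(\lambda)=\{0\}$, and Proposition \ref{outgoing}(3)
gives the continuous extension of the resolvent. In particular $A$ is
purely absolutely continuous near $\lambda$.

The singular part of every spectral measure is therefore carried by a
countable set, and there is no singular continuous spectrum. Proposition
\ref{ac} applies both to $G$ and to the tree, which has no singular
spectrum. This proves (3). The implication $(3)\Rightarrow(1)$ is clear.

By Proposition \ref{outgoing}(1), eigenvalues in $I$ have multiplicity at
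most $|K'|$. Finally, apply Proposition \ref{key} to an orthonormal family
of real eigenfunctions $u_j$. Bessel's inequality gives
$$\sum_j\lambda_j^2(4q-\lambda_j^2)\leq C\sum_{x\in K'}\sum_ju_j(x)^2
\leq C|K'|,$$
which is \eqref{evsum}.

\section{Proof of Theorem \ref{ram}}

On $G_Y$, let $h=1$ at the vertices of $Y$, and
$h=\frac{2\sqrt q}{q+1}q^{-k/2}$ at distance $k+1$ from them. Then $Lh=0$,
so $G_Y$ is Ramanujan by Schur's test. The function equal to $1$ and $-1$
on the two vertex classes of $Y$, and to zero elsewhere, lies in $\ker A$.

Now let $G$ be any Ramanujan graph. By Theorem \ref{main}, it remains to
find the eigenvalues. Taking $F_0=\emptyset$ in \eqref{passage} and letting
$t\downarrow2\sqrt q$, we obtain $h>0$ with $Lh\geq0$ everywhere. By Lemma
\ref{harnack} and \eqref{xi rec}, the function $\xi$ of \eqref{xi} obeys
\begin{equation}\label{super}
\xi\geq0,\qquad\sum_{e\to f}\xi(f)\leq\sqrt q\,\xi(e),\qquad
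\xi(e)+\xi(\bar e)>0.
\end{equation}

\begin{lemma}\label{threshold}
The points $\pm2\sqrt q$ are not eigenvalues.
\end{lemma}

\begin{proof}
The modulus of an eigenfunction would maximize the quadratic form of $A$,
and so would be a positive $l^2$ solution of $Lh=0$. For this $h$,
$$\sum_e\xi(e)\xi(\bar e)=(q+1)\langle h,Ah\rangle-2\sqrt q\,(q+1)\|h\|^2=0.$$
As $\xi\geq0$, every edge has $h(e^+)/h(e^-)=q^{\pm1/2}$. At a maximum of
$h$ this gives $Ah=(q+1)q^{-1/2}h<2\sqrt q\,h$, a contradiction.
\end{proof}

\begin{lemma}\label{rigid}
Let $u$ be a real $l^2$ eigenfunction with $|\lambda|<2\sqrt q$, and define
$a$ by \eqref{a}.
\begin{enumerate}
\item If $\xi(e)=0$, then $a(e)=0$.
\item If $u(e^-)\neq0$, then $\xi(\bar e)=\sqrt q\,\xi(e)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be any admissible set. By Proposition \ref{outgoing}(1) and Lemma
\ref{edge form}, $|a|\leq N(\chi|a|)$. If $\xi(e)=0$, then $\xi$ vanishes
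along every path $(e_0,\dots,e_n)$ with $e_0=e$, so
$h(e_n^+)=q^{-n/2}h(e^+)$. Thus no such path can end in $K$ once $n$ is
large. It follows that $a(e_n)=0$ for all these paths when $n$ is large,
and \eqref{a rec} gives (1).

For (2) we argue as in Section 5, with $\xi$ in place of $\eta$. Redefine
$Q=|a|^2/\xi$, with $Q=0$ where $\xi=0$, and for every edge $f$ put
$$D(f)=q^{-1/2}\sum_{f\to e}Q(e)-Q(f).$$
Then $D\geq0$, since (1), \eqref{a rec} and \eqref{super} give
\begin{equation}\label{cs}
|a(f)|^2\leq\frac1q\sum_{f\to e}Q(e)\sum_{f\to e}\xi(e)
\leq q^{-1/2}\xi(f)\sum_{f\to e}Q(e).
\end{equation}
By \eqref{minimal} and \eqref{super}, $N(\chi\xi)\leq\xi$. Cauchy--Schwarz
gives $|a|^2\leq N(\chi Q)\,N(\chi\xi)$, and so $Q\leq N(\chi Q)$. Using
\eqref{super}, then this bound with \eqref{reverse}, we obtain
\begin{align*}
\sum_{f^+\in K}\xi(\bar f)\bigl(Q(f)+D(f)\bigr)
&\leq\sum_{e^-\in K}\xi(\bar e)Q(e)\\
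&\leq\sum_{f^+\in K}\bigl(N(\chi\xi)\bigr)(\bar f)\,Q(f)
\leq\sum_{f^+\in K}\xi(\bar f)Q(f).
\end{align*}
These sums are finite, and $K$ may be taken arbitrarily large. Hence
$\xi(\bar f)D(f)=0$ for every $f$.

Let $u(x)\neq0$, and let $e_0,\dots,e_q$ be the edges leaving $x$. By
\eqref{imag} and (1), all $\xi(e_i)$ are positive. So $D(\bar e_i)=0$, and
both inequalities in \eqref{cs} are equalities for $f=\bar e_i$. The first
says that $a(e_j)/\xi(e_j)$ is the same for all $j\neq i$. As $i$ is
arbitrary and $q\geq2$, it is the same for all $j$. By \eqref{imag}, the
$\xi(e_j)$ are then all equal. The second equality now reads
$q\,\xi(e_i)=\sqrt q\,\xi(\bar e_i)$.
\end{proof}

Suppose $A$ has an eigenvalue $\lambda$, with real eigenfunction $u$. By
Lemma \ref{threshold}, $|\lambda|<2\sqrt q$. The conclusion of Lemma
\ref{rigid}(2) cannot hold for both $e$ and $\bar e$, so $u$ vanishes at
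every neighbor of $\supp u$. Hence $\lambda=0$.

Let $y$ be such a neighbor. Since $(Au)(y)=0$, there are two different
edges $e,e'$ from $\supp u$ to $y$. Let $r$ be the sum of $\xi$ over the
$q-1$ edges leaving $y$ other than $\bar e$ and $\bar e'$. By \eqref{super}
and Lemma \ref{rigid}(2),
$$\sqrt q\,\xi(e')+r\leq\sqrt q\,\xi(e),\qquad
\sqrt q\,\xi(e)+r\leq\sqrt q\,\xi(e'),$$
so $r=0$. By Lemma \ref{rigid}(1), $u$ vanishes at the ends of these $q-1$
edges, and therefore takes opposite values at the origins of $e$ and $e'$.
Regarding each such $y$ as an edge, we make $\supp u$ into a
$(q+1)$-regular graph, which the sign of $u$ shows to be bipartite. Let $Y$
be one of its components, and let $\widehat Y\subseteq G$ be its
subdivision. As $|u|$ is constant on $Y$ and $u\in l^2$, the graph $Y$ is
finite.

Consider the paths that begin at a vertex of $\widehat Y$ with an edge not
in $\widehat Y$. By \eqref{super}, $\xi$ vanishes on all their edges. If
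$\xi(g)=0$, then $\bar g$ is the only edge leaving $g^+$ on which $\xi>0$.
So $g$ is determined by $g^+$. Moreover $g^+\notin\widehat Y$, since every
vertex of $\widehat Y$ has at least two outgoing edges with $\xi>0$.
Tracing backwards, we see that different paths of this kind end at
different vertices, all outside $\widehat Y$. They therefore form disjoint
trees, and since $G$ is connected, $G=G_Y$.

By Lemma \ref{rigid}(1), $u$ vanishes on these trees, so it is a multiple of
the null vector described at the start of this section. Finally,
$\widehat Y$ does not depend on $u$: it is the largest finite subgraph of
$G$ in which all degrees are at least two, and the vertices of $Y$ are its
vertices of degree $q+1$. Hence $\dim\ker A=1$, and the proof is complete.

\end{document}
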